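\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,enumitem}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}
\title{Min-Cut Sparsifiers and Edge-Connectivity\\ in Deterministic Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lo, Schmidt and Thorup showed that a simple graph with $n$ vertices, $m$ edges and minimum degree $\delta$ can be contracted in time $\tilde O(m)$ to a multigraph with $O(n/\delta)$ vertices and $O(n)$ edges without losing any non-trivial min-cut.

We compute such a contraction deterministically in time $O(m)$. More generally, let $\lambda$ be the edge-connectivity and let $1\le t\le\delta$. In the same time, we preserve all non-trivial cuts of size at most $\lambda+\delta-t$ with $O(n/t)$ vertices and $O(n\delta/t)$ edges. Both bounds are tight over the whole range of $t$.

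We also give a deterministic min-cut algorithm for multigraphs with running time $O(m+\lambda^2n)$, which removes the logarithmic factor from Gabow's bound. Together, the two results compute a min-cut of any simple graph in deterministic linear time. The previous deterministic bound for all simple graphs was $O(m\log^2n\,(\log\log n)^2)$, due to Henzinger, Rao and Wang.
\end{abstract}

\section{Introduction}
The fastest deterministic algorithms for the edge-connectivity of a simple graph work in two stages. They first contract vertex sets that are not split by any non-trivial min-cut, where a cut is \emph{non-trivial} if both of its sides have at least two vertices. They then compute a min-cut of the small multigraph that remains. So far, each stage has cost logarithmic factors.

In this paper, we carry out both stages in linear time. Our algorithms use no randomness and no expander decomposition.

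\subsection{Previous Work}
Kawarabayashi and Thorup~\cite{KT} introduced the two-stage approach. They contract to $\tilde O(n/\delta)$ vertices and $\tilde O(n)$ edges, where $\tilde O$ hides logarithmic factors, and find a min-cut in time $O(m\log^{12}n)$. Henzinger, Rao and Wang~\cite{HRW} lowered the time to $O(m\log^2n\,(\log\log n)^2)$. To our knowledge, this has remained the best deterministic bound that holds for all simple graphs; later work simplified the method~\cite{Sar,EHZ} and achieved time $\tilde O(m)$ for weighted graphs~\cite{HLRW}.

Lo, Schmidt and Thorup~\cite[Theorem~2]{LST} obtained the optimal size of $O(n/\delta)$ vertices and $O(n)$ edges; for the edge bound, see also~\cite{RSW}. Their construction takes time $\tilde O(m)$ and starts from a cactus representation of all min-cuts, so it needs the min-cut problem to be solved first. Ghaffari, Nowicki and Thorup~\cite{GNT} reached the same size directly by a Monte Carlo algorithm. It runs in time $O(m\log n)$ and preserves, with high probability, all non-trivial cuts of size at most $(2-\varepsilon)\lambda$ for a fixed $\varepsilon>0$. They deduced Monte Carlo min-cut algorithms with running times $O(m\log n)$ and $O(m+n\log^3n)$. Very recently, Gholami and Hajiaghayi~\cite{GH} announced Monte Carlo min-cut algorithms that run in linear time.

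For the second stage, the standard tool is Gabow's algorithm~\cite{Gabow}, which takes time $O(m+\lambda^2n\log n)$ on multigraphs. Korhonen~\cite{Kor} showed that $k$-edge-connected components can be computed in time $k^{O(k^2)}m$, which is linear for constant $k$.

\subsection{Our Results}
Our first result makes the running time in~\cite[Theorem~2]{LST} linear and extends that theorem to larger cuts. The constants hidden in our $O$-notation are absolute.

\begin{theorem}\label{thm:sparse}
Let $G$ be a simple graph with $n$ vertices, $m$ edges, minimum degree $\delta$ and edge-connectivity $\lambda$, and let $1\le t\le\delta$. Given $G$ and $t$, one can deterministically contract vertex sets of $G$ in time $O(m)$ such that $O(n/t)$ vertices and $O(n\delta/t)$ edges remain and every non-trivial cut of size at most $\lambda+\delta-t$ is preserved.
\end{theorem}

The case $t=\delta$ gives the sparsifier of~\cite{LST}, and $t=\varepsilon\delta$ covers all cuts that are preserved in~\cite{GNT}. Section~\ref{sec:tight} shows that both size bounds are asymptotically optimal for every integer $t$. Our second result improves Gabow's bound.

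\begin{theorem}\label{thm:multi}
A min-cut of a connected multigraph with $n\ge2$ vertices, $m$ edges and edge-connectivity $\lambda$ can be computed deterministically in time $O(m+\lambda^2n)$.
\end{theorem}

Since $\delta^2\cdot n/\delta=O(m)$, the two algorithms combine as follows.

\begin{theorem}\label{thm:linear}
A min-cut of a simple graph with $n\ge2$ vertices and $m$ edges can be computed deterministically in time $O(n+m)$.
\end{theorem}

Our constants are large, and we have not optimized them. Theorem~\ref{thm:linear} finds one min-cut; we do not obtain a linear-time construction of the cactus of all min-cuts.

\subsection{Technical Overview}
For Theorem~\ref{thm:sparse}, we reduce the number of edges by a constant factor in each round. We color the vertices with a constant number of colors so that most vertices have many neighbors of every color. For each color, we project the graph onto that color class and sparsify the projection. The colors then vote on which edges to keep. The projections are a deterministic counterpart of the star contractions of Apers et al.~\cite{AEG}. Voting on edges appears in~\cite{GNT}, and our treatment of loose vertices is the shaving of~\cite{KT}.

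For Theorem~\ref{thm:multi}, we follow Karger~\cite{Karger} in packing forests, one of which has at most two edges in a given min-cut. The packing adapts the push-relabel method with nested spans of Quanrud~\cite{Quanrud}, which builds on Frank and Mikl\'os~\cite{FM}. As in~\cite{GH}, we stop before the forests are spanning trees. Gholami and Hajiaghayi go on to complete one forest recursively. We instead show that, for every forest, either a min-cut that it crosses at most twice can be matched by a cut found directly, or almost all edges of the forest can be contracted. The contracted graphs are so small that we can recurse on all of them.

\section{Preliminaries}
Multigraphs are finite, undirected and unweighted, and loops are always discarded. A \emph{cut} of a multigraph $H$ is a set $\emptyset\ne X\subsetneq V(H)$; its \emph{sides} are $X$ and $V(H)-X$. An edge \emph{crosses} a vertex set $X$ if exactly one of its ends is in $X$, and the \emph{size} $d_H(X)$ is the number of such edges. We write $d_H(v)$ for the degree of $v$ and $\lambda(H)$ for the size of a min-cut, and drop subscripts where possible. Symmetric difference is denoted by $\sd$.

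For a partition $\mathcal P$ of $V(H)$, let $H/\mathcal P$ be the multigraph obtained by contracting every class; parallel edges are kept. The partition \emph{preserves} a cut if the cut is a union of classes. We work on a word RAM with words of logarithmic length and use three known tools.

\begin{lemma}[\cite{NI}]\label{lem:NI}
The edges of a multigraph $H$ with $N$ vertices can be partitioned in linear time into forests $E_1,E_2,\dots$ such that, for every integer $k\ge1$, the set $E_1\cup\dots\cup E_k$ contains at least $\min\{k,d(X)\}$ of the edges crossing any cut $X$.
\end{lemma}

We call the spanning subgraph with edge set $E_1\cup\dots\cup E_k$ the \emph{$k$-certificate} of $H$. It has at most $kN$ edges and contains every edge that crosses a cut of size at most $k$. The components formed by the remaining edges give the \emph{$k$-partition} of $H$. This partition preserves all cuts of size at most $k$, and at most $kN$ edges join different classes.

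\begin{lemma}[\cite{GG}]\label{lem:exp}
There is an integer $\Delta$ such that, for every $a\ge1$, one can construct in time $O(a)$ a multigraph with $a$ vertices and maximum degree at most $\Delta$ in which $d(Y)\ge|Y|$ for every vertex set $Y$ with $|Y|\le a/2$.
\end{lemma}

To get this form, take the Margulis--Gabber--Galil expander on $\lceil\sqrt a\rceil^2\le2a$ vertices, identify disjoint pairs of vertices until $a$ vertices are left, and repeat every edge a constant number of times.

\begin{lemma}[\cite{HT,GT}]\label{lem:trees}
A rooted forest can be preprocessed in linear time such that lowest common ancestors are found in constant time. Moreover, a union-find structure on its vertices, in which every union is along a forest edge and a find returns the topmost vertex of a set, takes constant amortized time per operation.
\end{lemma}

\section{Contraction-Based Sparsification}
Let $G=(V,E)$ be a simple graph with minimum degree $\delta\ge1$. Call a cut \emph{stable} if it has size at most $2\delta$ and every vertex $v$ has at least $d(v)/3$ neighbors on its own side. This is a variant of the friendly cuts of~\cite{AKT}. The following key lemma implies Theorem~\ref{thm:sparse} for all $t$ at once.

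\begin{lemma}\label{lem:key}
In time $O(m)$, one can compute a partition $\mathcal P$ of $V$ that preserves all stable cuts and for which $G/\mathcal P$ has $O(n/\delta)$ vertices and $O(n)$ edges.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:sparse}}
The cuts in question have size at most $2\delta$, as $\lambda\le\delta$. It therefore suffices to preserve them by a partition with $O(n/t)$ classes: contracting these classes, and then the $2\delta$-partition of the result, leaves $O(n\delta/t)$ edges. If $t<16$, we take the partition into singletons.

Let $t\ge16$ and take $\mathcal P$ from Lemma~\ref{lem:key}. Only $O(n/t)$ vertices have at least $t/4$ neighbors outside their class of $\mathcal P$. We make all of them singletons, which gives a partition $\mathcal P'$ with $O(n/t)$ classes.

Let $X$ be a non-trivial cut with $d(X)\le\lambda+\delta-t$. If a vertex $v$ has $a$ neighbors on its own side, moving $v$ to the other side gives a cut of size $d(X)+2a-d(v)\ge\lambda$. Hence $a\ge t/2$.

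Starting from $X$, repeatedly move any vertex $v$ that has fewer than $d(v)/3$ neighbors on its current side. Every move lowers the size by more than $\delta/3$, so there are at most five moves. The final set $X'$ is a stable cut, $\emptyset$ or $V$, and is thus a union of classes of $\mathcal P$. It separates every $v\in X\sd X'$ from at least $t/2-4\ge t/4$ of the neighbors of $v$. Hence all vertices of $X\sd X'$ are singletons of $\mathcal P'$, and $\mathcal P'$ preserves $X$. \qed

\subsection{Proof of Lemma~\ref{lem:key}}
Set $c:=80\Delta+82$ and $r:=1080c$. If $\delta<8r^3$, the $2\delta$-partition of $G$ has the required size, so assume $\delta\ge8r^3$.

Call a partition \emph{admissible} if it preserves all stable cuts and every class is a singleton or has more than $\delta/2$ vertices. Let $\mathcal P$ be admissible and let $H:=G/\mathcal P$ have $\mu$ edges. Let $U\subseteq V(H)$ be the set of singletons and $W:=V(H)-U$. The vertices of $U$ have the same degrees as in $G$, and $H[U]$ is simple. Furthermore,
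\begin{equation}\label{eq:UW}
|U|\le2\mu/\delta\qquad\text{and}\qquad|W|\le2n/\delta.
\end{equation}

\begin{lemma}\label{lem:round}
Given $H$, one can find in time $O(\mu+n)$ a set $E^*$ of at most $\mu/4+180cn$ edges of $H$ that contains every edge crossing a stable cut.
\end{lemma}

We first deduce Lemma~\ref{lem:key}. Turn every component of $H-E^*$ that comprises more than $\delta/2$ vertices of $G$ into a class, and dissolve the other components, which lie in $U$, into singletons. The new partition is admissible. A vertex of a dissolved component has fewer than $\delta/2$ neighbors in it, and hence more incident edges in $E^*$ than inside the component. So at most $|E^*|$ edges lie inside dissolved components, and the new contraction has at most $2|E^*|\le\mu/2+360cn$ edges.

We start with singletons and repeat this step while $\mu>1440cn$. Each step reduces $\mu$ to at most $3\mu/4$, so the total time is $O(m)$. In the end $\mu=O(n)$, and there are $O(n/\delta)$ classes by~\eqref{eq:UW}. It remains to prove Lemma~\ref{lem:round}.

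\begin{proof}[Proof of Lemma~\ref{lem:round}]
A \emph{port} of $v\in U$ is a pair $(v,e)$, where $e$ is an edge of $H$ at $v$. Its \emph{target} is the other end of $e$.

\medskip\noindent\emph{Coloring.}
We divide the ports into groups. For each $u\in U$, the ports with target $u$ form one group, and every port with target in $W$ forms a group by itself. As $H[U]$ is simple, no group contains two ports of the same vertex. We give the groups colors from $\{1,\dots,r\}$ one after another. Let $a_i(v)$ be the current number of ports of $v$ with color $i$, and let $a(v):=\sum_ia_i(v)$. The next group gets a color $i$ that minimizes the sum of $a_i(v)$ over its ports $(v,e)$. A vertex $u\in U$ inherits the color of the group with target $u$.

Consider $\Phi:=\sum_{v\in U}\sum_i(a_i(v)-a(v)/r)^2$. Giving color $i$ to a port of $v$ increases $\Phi$ by $2a_i(v)+1-(2a(v)+1)/r$, whose average over $i$ is less than one. Our choice therefore increases $\Phi$ by at most the size of the group, and finally $\Phi\le2\mu$.

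Call $v\in U$ \emph{balanced} if $a_i(v)\ge d(v)/(2r)$ for all $i$. Every other vertex of $U$ contributes at least $\delta^2/(4r^2)$ to $\Phi$, so there are at most $8r^2\mu/\delta^2\le\mu/(r\delta)$ of them. Let $W'$ consist of $W$ and these unbalanced vertices, and let $R_i$ consist of $W'$ and the vertices of color $i$. By~\eqref{eq:UW},
\begin{equation}\label{eq:R}
\sum_i|R_i|\le|U|+r|W'|\le(3\mu+2rn)/\delta.
\end{equation}

\medskip\noindent\emph{Projecting.}
Obtain $H^\circ$ from $H$ by replacing every balanced vertex $v$ with its ports, attaching each edge $e$ at $v$ to the port $(v,e)$, and placing an expander from Lemma~\ref{lem:exp} on the ports of $v$.

For every color $i$, we define a map $p_i\colon V(H^\circ)\to R_i$ that is the identity on $W'$. For a balanced vertex $v$, assign to each port of $v$ a port of $v$ of color $i$ as its \emph{proxy}, using no proxy more than $2r$ times. Then $p_i$ sends each port to the target of its proxy. Let $H_i$ be the multigraph on $R_i$ that has an edge $p_i(x)p_i(y)$ for each edge $xy$ of $H^\circ$, and let $\mathcal Q_i$ be the $c\delta$-partition of $H_i$.

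The \emph{$i$-label} of $x\in V(H^\circ)$ is the class of $\mathcal Q_i$ that contains $p_i(x)$. The $i$-label of a balanced vertex is the $i$-label shared by more than half of its ports. If there is none, the vertex gets a private label. Now every vertex of $H$ has an $i$-label.

\medskip\noindent\emph{Voting.}
An edge of $H$ is \emph{kept} if its ends have different $i$-labels for more than $r/5$ colors $i$. A vertex $v\in U$ is \emph{loose} if at least $d(v)/4$ of its edges are kept. Let $E^*$ consist of the kept edges and all edges at loose vertices. As $r$ and $\Delta$ are constants, all of this takes time $O(\mu+n)$.

\medskip\noindent\emph{The size of $E^*$.}
Fix $i$. At most $c\delta|R_i|$ edges of $H^\circ$ have ends with different $i$-labels; call them \emph{mixed}. Call a port of a balanced vertex $v$ \emph{deviant} if its $i$-label differs from that of $v$. The deviant ports of $v$ with any one label number at most $d(v)/2$, so at least as many expander edges leave them, and these edges are mixed. Hence there are at most twice as many deviant ports as mixed expander edges. An edge of $H$ whose ends have different $i$-labels has a deviant port or is itself mixed in $H^\circ$. There are thus at most $2c\delta|R_i|$ such edges. By~\eqref{eq:R}, the number of kept edges is at most
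\[
\frac5r\sum_i2c\delta|R_i|\le\frac{30c\mu}{r}+20cn=\frac\mu{36}+20cn.
\]
The degrees of the loose vertices sum to at most eight times this number, which gives the bound on $|E^*|$.

\medskip\noindent\emph{Correctness.}
Let $X$ be a stable cut, viewed as a cut of $H$. Let $b_i(v)$ be the number of ports $(v,e)$ of color $i$ for which $e$ crosses $X$. Then $\sum_{i,v}b_i(v)\le4\delta$. Call $i$ \emph{good} if $\sum_vb_i(v)\le40\delta/r$; all but at most $r/10$ colors are good.

A port of a balanced vertex $v$ is \emph{misplaced} by $p_i$ if $X$ separates its image from $v$. At most $2rb_i(v)$ ports of $v$ are misplaced. An edge of $H_i$ that crosses $X\cap R_i$ stems from an edge of $H$ that crosses $X$ or from an edge at a misplaced port. For good $i$, we thus have
\[
d_{H_i}(X\cap R_i)\le2\delta+(\Delta+1)\cdot2r\cdot40\delta/r=c\delta,
\]
so every class of $\mathcal Q_i$ lies on one side of $X$.

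Call $v\in V(H)$ \emph{calm} if $v\in W$ or fewer than $d(v)/40$ of its edges cross $X$. At most $160$ vertices are not calm, and they all lie in $U$. If $v$ is calm and balanced, then $b_i(v)<d(v)/(4r)$ for all but at most $r/10$ colors. For such a color, fewer than half of the ports of $v$ are misplaced, so the $i$-label of $v$ is private or is a class that meets the side of $v$. For $v\in W'$, the latter holds for every color. Consequently,
\begin{equation}\label{eq:calm}
\text{calm vertices on opposite sides have different labels for at least $7r/10$ colors.}
\end{equation}

Suppose that $v\in U$ is not loose. As $X$ is stable, more than $d(v)/3-d(v)/4>160$ edges at $v$ are neither kept nor crossing. Since $H[U]$ is simple, one of them leads to a calm vertex. So every vertex of $H$ that is not loose is calm or is joined to a calm vertex on its side by an edge that is not kept. If an edge outside $E^*$ crossed $X$, we would get a path of at most three edges, none of them kept, between calm vertices on opposite sides. Their labels would differ for at most $3r/5$ colors, contradicting~\eqref{eq:calm}.
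\end{proof}

\subsection{Tightness}\label{sec:tight}
Let $1\le t\le\delta$ be integers and take disjoint cliques $K_1,\dots,K_p$ on $\delta+1$ vertices each, where $p\ge2$.

Suppose first that $t\le\delta/2$, and set $a:=\lfloor\delta/(2t)\rfloor$. For every $i<p$, add a set $A_i$ of $a$ new vertices, each with $t$ neighbors in $K_i$ and $\delta-t$ neighbors in $K_{i+1}$. This graph has minimum degree $\delta$ and $n=\Theta(p\delta)$ vertices. A cut that splits a clique, or has all cliques on one side, has size at least $\delta$. Every other cut separates two consecutive cliques and has size at least $at$. The cuts $X_i:=K_1\cup A_1\cup\dots\cup A_{i-1}\cup K_i$ with $i<p$ attain this value, so $\lambda=at$. For $v\in A_i$, the cut $X_i\cup\{v\}$ has size $\lambda+\delta-2t$. Preserving both it and $X_i$ forces $v$ to remain a singleton. Hence $\Omega(n/t)$ vertices and $\Omega(n\delta/t)$ edges must remain.

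If $t>\delta/2$, join consecutive cliques by matchings of size $\delta$ instead. Then the minimum degree and the edge-connectivity are $\delta$, and each matching is the edge set of a non-trivial min-cut. So $\Omega(n/\delta)$ vertices and $\Omega(n)$ edges must remain, which again matches Theorem~\ref{thm:sparse}.

\section{Computing a Min-Cut}
Fix an integer $\ell\ge1$, which serves as a lower bound on the edge-connectivity, and set
\[
k:=\lceil12\ell/11\rceil\qquad\text{and}\qquad q:=4\ell.
\]
Then $\ell<k\le2\ell$. In the next two lemmas, $H$ is a multigraph with $N\ge2$ vertices, at most $kN$ edges and $\lambda(H)\ge\ell$. All forests have vertex set $V(H)$. A forest \emph{spans} $H-B$ if both ends of every edge of $H-B$ lie in the same tree of the forest; the forest itself may use edges of $B$.

\begin{lemma}\label{lem:pack}
For every integer $s\ge k$, one can compute in time $O(k^2N+kN\log^2s)$ forests $F_1,\dots,F_q$ of $H$ and a set $B$ of $O(kN(\log s)/s)$ edges such that every $F_i$ spans $H-B$ and every edge of $H$ lies in at most $11$ of the forests.
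\end{lemma}

\begin{lemma}\label{lem:reduce}
Given $B\subseteq E(H)$ and a forest $F$ that spans $H-B$, one can compute in time $O(kN)$ a partition $\mathcal P$ of $V(H)$ with $1+O(k^2|B|)$ classes, and at most one cut $Y$, with the following property. If a cut $X$ with $d(X)<k$ is crossed by at most two edges of $F$, then $Y$ exists and $d(Y)\le d(X)$, or $\mathcal P$ preserves a cut of size at most $d(X)$.
\end{lemma}

\subsection{Proofs of Theorems~\ref{thm:multi} and~\ref{thm:linear}}
Let $s:=Ck^5$ for a sufficiently large integer constant $C$. The following procedure receives $H$ as above. It returns a min-cut if $\lambda(H)<k$, and reports $\lambda(H)\ge k$ otherwise.
\begin{enumerate}
\item Compute $F_1,\dots,F_q$ and $B$ by Lemma~\ref{lem:pack}.
\item Apply Lemma~\ref{lem:reduce} to each $F_i$, obtaining $\mathcal P_i$ and possibly a cut $Y_i$.
\item For every $i$ with $|\mathcal P_i|\ge2$, recurse on the $k$-certificate of $H/\mathcal P_i$.
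\item Take a smallest cut among the $Y_i$ and the cuts found recursively, viewed as cuts of $H$. Return it if it exists and has size less than $k$. Otherwise report $\lambda(H)\ge k$.
\end{enumerate}

The graphs in Step~3 have edge-connectivity at least $\ell$, and passing to the $k$-certificate changes neither the cuts of size less than $k$ nor their sizes. Suppose that $X$ is a min-cut with $d(X)<k$. Then $d(X)<12\ell/11$, so the forests cross $X$ at most $11d(X)<3q$ times in total. Some $F_i$ thus crosses $X$ at most twice. By Lemma~\ref{lem:reduce} and induction, Step~4 returns a min-cut.

Apart from the recursive calls, the procedure takes time $O(k^2N)$. If $B=\emptyset$, there is no recursive call. Otherwise, the graphs in Step~3 together have
\[
O(qk^2|B|)=O(k^4N(\log s)/s)
\]
vertices, which is at most $N/2$ if $C$ is large enough. The total time is therefore $O(k^2N)$.

For Theorem~\ref{thm:multi}, compute the forests of Lemma~\ref{lem:NI} once. Start with $\ell=1$ and run the procedure on the $k$-certificate of the input. Whenever it reports $\lambda\ge k$, replace $\ell$ with $k$ and repeat. The values of $\ell$ grow geometrically and never exceed $\lambda$, so the time is $O(m+\lambda^2n)$.

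For Theorem~\ref{thm:linear}, we may assume that the simple graph $G$ is connected. Let $\overline G$ be its contraction from Theorem~\ref{thm:sparse} with $t=\delta$. If $\lambda(G)<\delta$, all min-cuts of $G$ are non-trivial, and so the min-cuts of $\overline G$ are those of $G$. Unless $\overline G$ is a single vertex, we run the above algorithm on $\overline G$, but stop as soon as $\ell\ge\delta$. This takes time $O(n+\delta^2\cdot n/\delta)=O(m)$. If no cut of size less than $\delta$ is found, a vertex of minimum degree is a min-cut of $G$. \qed

\subsection{Proof of Lemma~\ref{lem:pack}}
We first pack ten copies of every edge into $q$ subgraphs with few components. Let $h:=\lceil6\log_2s\rceil$. Every copy has a \emph{level} in $\{0,\dots,h\}$, which is initially $0$.

Let $\rho$ be a new vertex. For $1\le i\le q$ and $0\le j<h$, we maintain a set $E_{ij}$ of copies of level $j$ and a set $A_{ij}$ of \emph{auxiliary} edges at $\rho$. All these sets are initially empty. A copy lies in at most one of them and is \emph{free} if it lies in none. For $0\le j\le h$, let $\Pi_{ij}$ be the partition of $V(H)\cup\{\rho\}$ into the components formed by $\bigcup_{j\le j'<h}(E_{ij'}\cup A_{ij'})$. Thus $\Pi_{ih}$ consists of singletons and $\Pi_{i,j+1}$ refines $\Pi_{ij}$.

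While there is a free copy $e$ of some level $j<h$, we do the following.
\begin{enumerate}[label=(\roman*)]
\item If the ends of $e$ lie in one class of $\Pi_{qj}$, raise the level of $e$ by one and skip the other steps.
\item Insert $e$ into $E_{ij}$, where $i$ is minimal such that the ends of $e$ lie in different classes of $\Pi_{ij}$.
\item If, for some $j'\le j$, the class of $\Pi_{ij'}$ that contains the ends of $e$ now has at least $s$ vertices and avoids $\rho$, take the largest such $j'$ and add to $A_{ij'}$ an edge from an end of $e$ to $\rho$.
\item For every $j'\le j$ with $|E_{ij'}|>1.1\,(|\Pi_{i,j'+1}|-|\Pi_{ij'}|)$, \emph{prune} $E_{ij'}$: retain a maximal subset that is acyclic after contracting the classes of $\Pi_{i,j'+1}$, and make the other copies free without changing their levels.
\end{enumerate}

\noindent\emph{Invariants.}
Pruning changes no partition and retains at most $|\Pi_{i,j'+1}|-|\Pi_{ij'}|$ copies. Hence the partitions only become coarser. After every iteration, all classes that avoid $\rho$ have fewer than $s$ vertices, and
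\begin{equation}\label{eq:prune}
|E_{ij}|\le1.1\,(|\Pi_{i,j+1}|-|\Pi_{ij}|)\qquad\text{for all $i$ and all $j<h$.}
\end{equation}

Moreover, $\Pi_{ij}$ always refines $\Pi_{i-1,j}$ for $i>1$. Indeed, the ends of the copy inserted in~(ii) lie in one class of $\Pi_{i-1,j}$ by the choice of $i$. The large class in~(iii) lies in a class of $\Pi_{i-1,j'}$, which must contain $\rho$ because of its size. In both cases, the ends of the new edge are then also in one class of the partitions with index $i-1$ at all lower levels.

\medskip\noindent\emph{Running time.}
For every partition, we store the members of each class and the class name of each vertex. When two classes merge, we rename the smaller one, except that the class of $\rho$ is never renamed. As the classes avoiding $\rho$ have size $O(s)$, a vertex is renamed $O(\log s)$ times per partition. This costs $O(qhN\log s)$ in total.

There are $O(kNh)$ level raises. An insertion into $E_{ij}$ decreases $|\Pi_{ij}|$, so there are at most $qhN$ insertions. Since the partitions are nested, $i$ is found by binary search. Apart from renaming and pruning, an insertion therefore takes time $O(\log q+h)$. Pruning a set takes time linear in its size, by a graph search on class names, and frees at least a fraction $1/11$ of its copies. We charge this time to the insertions of those copies. Altogether, the process ends after time $O(kN\log^2s)$.

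\medskip\noindent\emph{The number of components.}
Let $G_i$ be the graph on $V(H)$ with the final edge set $\bigcup_jE_{ij}$. If $V(H)$ is a class of some $\Pi_{qj}$, then $N<s$, no auxiliary edge exists, and all $G_i$ are connected.

Otherwise, let $x_j:=|\Pi_{qj}|-1$ be the number of classes of $\Pi_{qj}$ that avoid $\rho$. Each of them is a cut of $H$, so at least $10\ell x_j/2$ copies join different classes of $\Pi_{qj}$. For $j<h$, such a copy has never been raised above level $j$, and hence it is not free at the end. By~\eqref{eq:prune},
\[
5\ell x_j\le\sum_{i=1}^q\sum_{j'\le j}|E_{ij'}|\le1.1\sum_{i=1}^q(|\Pi_{i,j+1}|-1)\le1.1\,qx_{j+1}=4.4\,\ell x_{j+1}.
\]
As $x_h=N$ and $0.88^6<1/2$, we get $x_0\le N/s$. Also $|A_{ij}|\le N/s$, because every edge added to $A_{ij}$ brings at least $s$ new vertices into the class of $\rho$ in $\Pi_{ij}$. Every component of $G_i$ is a class of $\Pi_{i0}$ that avoids $\rho$ or is incident to an auxiliary edge. So $G_i$ has at most $(h+1)N/s$ components.

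\medskip\noindent\emph{The set $B$.}
Start with $B:=\emptyset$. For $i=1,\dots,q$, take a maximal forest of $G_i$, regarded as a forest of $H$. Extend it by edges of $H-B$ to a forest $F_i$ that spans $H-B$, and put the added edges into $B$. This takes time $O(kN)$ per forest, and $F_i$ still spans $H-B$ when $B$ grows. In the end, $|B|\le q(h+1)N/s$. An edge of $H$ is used at most ten times through its copies and at most once in an extension. \qed

\subsection{Proof of Lemma~\ref{lem:reduce}}
We will mark $O(k^2|B|)$ edges of $F$ and let $\mathcal P$ consist of the components of $F$ without the marked edges. This gives the claimed number of classes: since $H$ is connected, $F$ has at most $|B|+1$ trees.

Root every tree of $F$, and call a path \emph{vertical} if it joins a vertex to one of its ancestors. Let the set $Z$ of \emph{terminals} consist of the roots and the ends of the edges in $B$, closed under taking lowest common ancestors. A \emph{spine} is the path from a terminal that is not a root to the nearest terminal above it. The spines are edge-disjoint, and we call the remaining edges of $F$ \emph{twigs}. If $B=\emptyset$, there is no spine and we will mark nothing. Otherwise there are $O(|B|)$ terminals and spines.

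Let $H':=H-B$. For $e\in E(F)$, let $D(e)$ be the set of vertices below $e$ and let $C(e)$ be the set of edges of $H'$ that cross $D(e)$. For $J\subseteq E(F)$, let $D(J)$ be the symmetric difference of the sets $D(e)$ with $e\in J$, and define the \emph{cost} $\gamma(J):=d_{H'}(D(J))$. We write $\gamma(e,f)$ for $\gamma(\{e,f\})$, so that
\begin{equation}\label{eq:cost}
\gamma(e,f)=|C(e)\sd C(f)|=|C(f)|-|C(e)|+2|C(e)-C(f)|.
\end{equation}
The set $D(e)\cap Z$ is empty if $e$ is a twig, and otherwise depends only on the spine of $e$.

The \emph{body} of a spine $P$ consists of the inner vertices of $P$ and all vertices connected to them by twigs. If an edge $f$ lies on another spine, then $D(f)$ contains or avoids the whole body of $P$. The \emph{list} $g_1,\dots,g_L$ of $P$ consists of the edges of $H'$ that have exactly one end in the body. We call this end \emph{near} and the other one \emph{far}. The list is ordered from top to bottom by the inner vertices to which the near ends are attached. The \emph{position} of $e\in E(P)$ is the number of entries whose near end is not in $D(e)$.

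For every position that occurs on $P$, choose an edge $e$ of that position with minimum $|C(e)|$ as its \emph{representative}. All this can be computed in time $O(kN)$; for the values $|C(e)|$, put $+1$ on both ends of every edge of $H'$ and $-2$ on their lowest common ancestor, and sum over subtrees.

If $e,e'\in E(P)$ have the same position, every edge of $C(e)\sd C(e')$ has both ends in the body of $P$. Then $C(e)\cap C(f)=C(e')\cap C(f)$ for every $f$ on another spine. Hence, for any two distinct spines, some cheapest pair with one edge from each consists of representatives.

Two representatives $e$ and $f$ on different spines are \emph{partners} if $\gamma(e,f)<k$. A representative is \emph{ambiguous} if it has partners on at least two spines. An ordered pair $(P,P')$ of spines is \emph{active} if some representative on $P$ that is not ambiguous has a partner on $P'$. We need two lemmas, whose proofs we postpone.

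\begin{lemma}\label{lem:count}
There are $O(k^2|B|)$ ambiguous representatives and $O(k^2|B|)$ active pairs.
\end{lemma}

\begin{lemma}\label{lem:query}
After preprocessing in time $O(kN)$, the following query takes time $O(k)$. Given $e\in E(F)$, find an edge $f\in S$ that minimizes $\gamma(e,f)$, together with this cost, or report that no $f\in S$ has $\gamma(e,f)<k$. Here $S$ may be
\begin{enumerate}[label=(\alph*),nosep]
\item the set of twigs other than $e$,
\item the set of other edges on the spine of $e$, or
\item the set of representatives outside the spine of $e$ and at most one further given spine.
\end{enumerate}
\end{lemma}

The algorithm for Lemma~\ref{lem:reduce} is as follows. In each step, sets of cost at least $k$ are ignored.
\begin{enumerate}
\item Among all sets $J$ that consist of one twig, two twigs or two edges of one spine, find a cheapest one and let $Y:=D(J)$.
\item For every spine $P$, mark the edges of a cheapest set that consists of one edge of $P$ and at most one twig.
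\item Mark all ambiguous representatives.
\item For every active pair $(P,P')$, mark a cheapest pair of partners $e\in E(P)$ and $f\in E(P')$ in which $e$ is not ambiguous.
\end{enumerate}
Steps~1 and~2 use queries of types~(a) and~(b). For Steps~3 and~4, one query of type~(c) finds a cheapest partner of each representative, and a second one, which excludes the spine of that partner, decides ambiguity. We group the results by pairs of spines with radix sort. The time is thus $O(kN)$, and $O(k^2|B|)$ edges are marked by Lemma~\ref{lem:count}.

Now let $X$ be a cut with $d_H(X)<k$, and suppose that the set $J$ of forest edges crossing $X$ has at most two elements. Then $X=X_0\sd D(J)$, where $X_0$ is the union of the trees whose roots lie in $X$. No edge of $H'$ crosses $X_0$, so
\begin{equation}\label{eq:split}
d_H(X)=\gamma(J)+|\{b\in B: b\text{ crosses }X\}|.
\end{equation}
In particular, $\gamma(J)<k$. The last term in~\eqref{eq:split} depends only on $X\cap Z$.

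Suppose first that all terminals are on one side, say $X\cap Z=\emptyset$. Then $X=D(J)$ and no spine contains exactly one edge of $J$, so $J$ is considered in Step~1. For every set $J'$ considered there, $D(J')$ is non-empty and avoids $Z$, and is thus a cut of $H$ of size $\gamma(J')$. Hence $d_H(Y)\le d_H(X)$.

Suppose now that both sides contain terminals. It suffices to find a set $J'$ of marked edges with $D(J')\cap Z=D(J)\cap Z$ and $\gamma(J')\le\gamma(J)$. For then $X_0\sd D(J')$ contains the same terminals as $X$, so it is a cut; it is preserved by $\mathcal P$, and has size at most $d_H(X)$ by~\eqref{eq:split}.

If no spine contains exactly one edge of $J$, take $J':=\emptyset$. If $J$ consists of one spine edge and at most one twig, Step~2 provides $J'$. Otherwise, $J$ has one edge on each of two spines $P$ and $P'$. Take a cheapest such pair $\{e,f\}$ that consists of representatives, with $e\in E(P)$. If $e$ and $f$ are both ambiguous, they are marked in Step~3. If, say, $e$ is not, then $(P,P')$ is active and Step~4 marks a pair of the same cost on these spines. This proves Lemma~\ref{lem:reduce}, up to the two postponed lemmas.

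\begin{proof}[Proof of Lemma~\ref{lem:count}]
We may assume $B\ne\emptyset$. Partition $V(H)$ into $O(|B|)$ \emph{cells}: the non-empty bodies and, for every terminal $z$, the set formed by $z$ and the vertices connected to it by twigs. If $e$ and $f$ are partners, $D(\{e,f\})$ splits no cell except possibly the bodies of their two spines. The \emph{far cell} of a list entry is the cell that contains its far end.

Two entries $g_a,g_b$ of one list, with $a<b$, form a \emph{link} if their far cells are different and all entries strictly between them, if any, have one common third far cell. Every entry is the first member of at most two links and the second member of at most two. As an edge of $H'$ occurs in at most two lists, it belongs to at most eight links. For every position $p$, at most three links of the list satisfy $a\le p<b$: such a link is $(g_p,g_{p+1})$, or it skips the maximal run of entries with equal far cells that contains $g_p$ or $g_{p+1}$.

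Let $e$ and $f$ be partners and $X:=D(\{e,f\})$. If $X$ separates the far ends of a link, then one of its two edges crosses $X$, or $X$ separates its near ends. The latter happens only across the position of $e$ or $f$. Hence
\begin{equation}\label{eq:links}
\text{$X$ separates the far ends of at most $8(k-1)+6<8k$ links.}
\end{equation}

Call a link \emph{critical} if there are partners $e$ and $f$ such that $D(\{e,f\})$ separates its far ends and neither of its far cells is the body of the spine of $e$ or $f$. We count critical links by sampling vertices, a device familiar from fault-tolerant spanners~\cite{DK}; it is used only in the analysis. Let $K$ be the multigraph on the cells in which every link joins its two far cells. Let $K'$ be the subgraph induced by choosing each cell independently with probability $1/2$. For a critical link with witnesses $e$ and $f$, with probability at least $1/16$ both far cells are chosen and neither of the two bodies is. By~\eqref{eq:links}, the link then crosses a cut of $K'$ of size less than $8k$, and so lies in the $8k$-certificate of $K'$. That certificate always has $O(k|B|)$ edges. Taking expectations, there are $O(k|B|)$ critical links.

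The \emph{anchors} of a spine with list $g_1,\dots,g_L$ are the numbers $0$, $L$, and $a$ for each critical link $(g_a,g_b)$ of this list. There are $O(k|B|)$ anchors in total. The entries \emph{between} two numbers $p\le p'$ are $g_{p+1},\dots,g_{p'}$. An entry \emph{misses} a spine if its far cell is not the body of that spine.

\medskip\noindent\emph{Claim.} Let $e\in E(P)$ have position $p$ and a partner $f\in E(P')$. Then $P$ has an anchor such that fewer than $k$ entries between it and $p$ miss $P'$.

\medskip
To see this, consider only the entries in the list of $P$ that miss $P'$. If fewer than $k$ of them have index at most $p$, or fewer than $k$ have index larger than $p$, take the anchor $0$ or $L$, respectively. Otherwise, let $X:=D(\{e,f\})$, which is crossed by fewer than $k$ edges of $H'$. Among the last $k$ entries with index at most $p$, some $g_x$ does not cross $X$. Among the first $k$ entries with larger index, some $g_y$ does not cross $X$. As $X$ separates the near ends of $g_x$ and $g_y$, it separates their far ends. No far cell of the entries under consideration is the body of $P$ or $P'$, so none is split by $X$. Hence two successive ones, $g_a$ and $g_b$ with $x\le a<b\le y$, have their far cells on opposite sides of $X$. They form a critical link, and the anchor $a$ proves the claim.

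\medskip
Call a representative \emph{deep} if its position differs by at least $2k$ from every anchor of its spine. Representatives on one spine have distinct positions, so only $O(k^2|B|)$ of them are not deep. Each of these is ambiguous or gives rise to at most one active pair.

It remains to consider the deep representatives whose positions lie between two consecutive anchors $a<a'$ of a spine. Let one of them have position $p$ and a partner on $P'$. By the claim, fewer than $k$ entries between $a$ and $p$ miss $P'$, or fewer than $k$ entries between $p$ and $a'$ do. In the first case, the body of $P'$ is the far cell of more than half of $g_{a+1},\dots,g_{a+2k}$. At most one spine $P^\uparrow$ has this property. In the same way, the second case determines a spine $P^\downarrow$. So these representatives give rise to at most two active pairs.

If such a representative is ambiguous, then $P^\uparrow\ne P^\downarrow$, the first case holds for $P^\uparrow$, and the second case holds for $P^\downarrow$. Take two ambiguous ones with positions $p<p'$. Between $p$ and $p'$, fewer than $k$ entries miss $P^\uparrow$ and fewer than $k$ miss $P^\downarrow$, while every entry misses at least one of the two. Thus $p'-p<2k$, and at most $2k$ deep representatives between $a$ and $a'$ are ambiguous. Summing over all pairs of consecutive anchors completes the proof.
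\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:query}]
Number the vertices of $F$ in preorder, so that every $D(e)$ is an interval. An edge of $C(e)$ has an \emph{inner} end in $D(e)$ and an \emph{outer} end. We associate three sequences with $e$:
\begin{itemize}[nosep]
\item all edges of $C(e)$, sorted by their inner ends;
\item those whose outer end precedes the inner end, sorted by their outer ends;
\item those whose outer end follows the inner end, sorted by their outer ends.
\end{itemize}
Let $C^*(e)$ consist of the first $k$ and the last $k$ members of each sequence (all members, if there are fewer than $k$). For every forest edge $f\ne e$,
\begin{equation}\label{eq:sketch}
\min\{k,|C(e)-C(f)|\}=\min\{k,|C^*(e)-C(f)|\}.
\end{equation}
Indeed, if $D(f)\subset D(e)$, then $C(e)-C(f)$ consists of the edges whose inner end is outside $D(f)$. If $D(f)\cap D(e)=\emptyset$, it consists of those whose outer end is outside $D(f)$. If $D(f)\supset D(e)$, it consists of those whose outer end is inside $D(f)$. In each case, $C(e)-C(f)$ is a union of prefixes and suffixes of the three sequences. If one of these has at least $k$ members, both sides of~\eqref{eq:sketch} equal $k$; otherwise they all lie in $C^*(e)$.

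We compute all sets $C^*(e)$ together. An edge $xy$ of $H'$ lies in $C(e)$ with inner end $x$ exactly if $e$ is on the vertical path from $x$ to the lowest common ancestor of $x$ and $y$. After bucket sorting, we therefore have six instances of the following task: given a sequence of $O(kN)$ vertical paths, find for every forest edge the first $k$ paths that contain it. We walk up the paths in order and record each path at its edges. Once an edge has $k$ records, we unite its ends in the structure of Lemma~\ref{lem:trees}, so that later walks skip it. Every step ends a walk or creates a record, so this takes time $O(kN)$.

Let $T_e$ be the union of the forest paths that join the two ends of an edge in $C^*(e)$. These $O(k)$ ends and their lowest common ancestors divide $T_e$ into $O(k)$ vertical \emph{segments}, and $|C^*(e)-C(f)|$ is the same for all edges $f$ of one segment. We sort the ends in preorder, for all $e$ in one radix sort. The lowest common ancestors of consecutive ends then give the segments, and subtree sums in the tree of segments give their values, in time $O(k)$ per edge $e$. We discard the segments whose value is at least $k$. By~\eqref{eq:sketch}, they contain no $f$ with $\gamma(e,f)<k$. On every other segment, \eqref{eq:cost} and~\eqref{eq:sketch} show that $\gamma(e,f)$ equals $|C(f)|$ plus a known constant.

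For each of the three query types, give weight $|C(f)|$ to the twigs, the spine edges or the representatives $f$, respectively, and weight $\infty$ to all other forest edges. A lightest edge on a given path can be found in constant time after the following standard preprocessing. Bucket sort the edges, unite their ends in order of decreasing weight, and record the unions in a binary forest. The lowest common ancestor of the two ends of the path in this forest is then the union caused by a lightest edge.

To answer a query, consider every remaining segment. In case~(a) we remove $e$ from it, in case~(b) we intersect it with the spine of $e$ and remove $e$, and in case~(c) we remove at most two spines. This leaves $O(1)$ vertical paths, which are found from lowest common ancestors and depths. A lightest edge of each of these paths, if its weight is finite, becomes a candidate, and its exact cost is its \emph{estimate}.

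We add one more candidate, an edge $f_0\in S$ with minimum $|C(f_0)|$, and give it the estimate $|C(e)|+|C(f_0)|\ge\gamma(e,f_0)$. It is available in constant time if we store the two lightest twigs, the two lightest edges of every spine, and the three spines whose lightest representatives are lightest, along with those representatives.

No estimate is below the true cost. Suppose that an optimal $f\in S$ has $\gamma(e,f)<k$. If $f$ lies in $T_e$, its segment yields a candidate with estimate $\gamma(e,f)$. If not, $C^*(e)\cap C(f)=\emptyset$, and~\eqref{eq:sketch} gives $|C^*(e)|<k$. Then $C^*(e)=C(e)$, so $\gamma(e,f)=|C(e)|+|C(f)|$, which is at least the estimate of $f_0$. Hence a candidate with the smallest estimate answers the query if that estimate is less than $k$, and otherwise no $f\in S$ has $\gamma(e,f)<k$.
\end{proof}

\end{document}
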